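\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{Completely isometric embeddings into noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le p<4$, $p\ne2$. We prove that an operator space is completely isometric to a subspace of a noncommutative $L_p$-space if and only if its Schatten $p$-norms satisfy one inequality with four terms. A version of this criterion holds for every $p$ that is not an even integer.

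We deduce that for $1\le p<q\le2$ every noncommutative $L_q$-space embeds completely isometrically into a noncommutative $L_p$-space. This solves a problem of Junge and Parcet. The embedding preserves QWEP, and the Schatten class $S_q^n$ is $(1+\eps)$-completely isomorphic to a subspace of some $S_p^m$.
\end{abstract}
\maketitle

\section*{Introduction}

The isometric theory of subspaces of classical $L_p$-spaces rests on a uniqueness theorem and an existence theorem. The first, due to Plotkin \cite{Plo} and Rudin \cite{Rud}, says that when $p$ is not an even integer, the norm of a unital subspace determines the joint distribution of its elements. The second says which norms occur \cite{BDK}:

\begin{thm}[Bretagnolle, Dacunha-Castelle, Krivine]\label{thm:BDK}
Let $1\le p\le2$.
\begin{itemize}
\item A real normed space is isometric to a subspace of an $L_p$-space if and only if the kernel $\|x-y\|^p$ is of negative type.
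\item If $p<q\le2$, every $L_q$-space is isometric to a subspace of an $L_p$-space.
\end{itemize}
\end{thm}

A noncommutative uniqueness theorem was found by de la Salle \cite{dlS}. He showed that the $*$-moments of bounded elements $x_i$ of a finite von Neumann algebra can be read off from the Taylor coefficients of $\|1+\sum a_i\otimes x_i\|_p^p$, where the $a_i$ are matrices. This paper is about existence. We start from an abstract family of norms, decide when their Taylor coefficients are the moments of some operators, and obtain analogues of both parts of Theorem \ref{thm:BDK}.

The second part has a long history in the noncommutative setting. Junge \cite{J00} constructed isometric embeddings at the Banach space level. For operator spaces, completely \emph{isomorphic} embeddings were obtained by Junge \cite{J05} for the operator Hilbert space, by Xu \cite{Xu} for the column and row spaces $C_q$ and $R_q$, and by Junge and Parcet \cite{JP06,JP08,JP10} for all noncommutative $L_q$-spaces, in answer to a question of Pisier. These proofs go through Khintchine and Rosenthal type inequalities and lose a constant. Junge and Parcet asked for a completely \emph{isometric} embedding of $L_q$ into $L_p$; see the introductions of \cite{JP06,JP10}, and also \cite{CHPPR}.

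\bigskip

We need some notation. All spaces are complex, and $L_p(\NN)$ is Haagerup's $L_p$-space of an arbitrary von Neumann algebra $\NN$ (see \cite{PX}). If $x\in M_{m,n}(E)$ is a rectangular matrix over an operator space $E$, its norm in Pisier's space $S_p[E]$ is
\begin{equation}\label{eq:Sp}
\|x\|_p=\inf\{\|a\|_{2p}\|v\|_{M_k(E)}\|b\|_{2p}:\ x=avb\},
\end{equation}
where $a,b$ are scalar matrices with their Schatten norms. By \cite[Chapter 1]{P98}, $\|x\oplus y\|_p^p=\|x\|_p^p+\|y\|_p^p$, and the completely bounded norm of a map can be computed with the norms \eqref{eq:Sp}. In particular a map is completely isometric exactly when it preserves them. The natural operator space structure of $L_p(\NN)$ is the one for which \eqref{eq:Sp} is the norm of $L_p(M_n\otimes\NN)$.

For matrices $x,y,z$ with the same number of columns, $[x;y]$ and $[x;y;z]$ denote the matrices obtained by stacking them vertically. Call two column indices adjacent if some row of $x$ has nonzero entries in both. We write $\dist_x(y,z)$ for the distance, in this graph, between the set of nonzero columns of $y$ and that of $z$.

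Our first main result describes the subspaces of noncommutative $L_p$-spaces.

\begin{thm}\label{thm:A}
Let $1\le p<\infty$, $p$ not an even integer. An operator space $E$ is completely isometric to a subspace of a noncommutative $L_p$-space if and only if the following holds.
\begin{itemize}
\item Case $p<2$: for all matrices $x,y,z$ over $E$ with the same number of columns,
\[
\|[x;y;z]\|_p^p+\|x\|_p^p\le\|[x;y]\|_p^p+\|[x;z]\|_p^p .
\]
\item Case $2<p<4$: the reverse inequality holds for all such $x,y,z$.
\item Case $p>4$: the norms $\|\cdot\|_p$ are G\^ateaux differentiable away from $0$, and whenever $\dist_x(y,z)\ge\lfloor p/4\rfloor$,
\begin{equation}\label{eq:main}
\sin\frac{\pi p}2\,\Big(\|[x;y]\|_p^p+\|[x;z]\|_p^p-\|[x;y;z]\|_p^p-\|x\|_p^p\Big)\ge0 .
\end{equation}
\end{itemize}
\end{thm}

For $p<4$ the condition on the distance is empty, so \eqref{eq:main} is also the inequality of the first two cases. The second main result answers the question of Junge and Parcet.

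\begin{thm}\label{thm:B}
Let $1\le p<q\le2$ and let $\MM$ be a von Neumann algebra. There is a von Neumann algebra $\NN$ and a linear complete isometry from $L_q(\MM)$ into $L_p(\NN)$. If $\MM$ is QWEP, then $\NN$ can be chosen QWEP.
\end{thm}

Here QWEP is Kirchberg's property of being a quotient of a $C^*$-algebra with the weak expectation property \cite{Oz}.

The range of exponents is the largest possible. For other pairs $p\ne q$, type, cotype and \cite{RX} exclude an isomorphic embedding of $\ell_q$ into $L_p(\NN)$ unless $q=2<p$, and in that case Junge showed that there is no completely isomorphic one (see \cite{P04}). Type III algebras cannot be avoided either: if $\MM=B(\ell_2)$, then $\NN$ cannot be semifinite \cite{Xu}.

\bigskip

The proofs use several earlier ideas. When $\dim E=1$ and $p<4$, inequality \eqref{eq:main} is the known strong sub- or superadditivity of $A\mapsto\Tr A^{p/2}$ \cite{AHP,BGS}. The link between such inequalities for $\Tr f(A)$ and operator monotonicity of $f'$ is studied in \cite{AHP,Pas}. Theorem \ref{thm:A} can be seen as a tracial counterpart of the noncommutative L\"owner theorems of Pascoe and Tully-Doyle \cite{PT1} and P\'alfia \cite{Pal}, and our proof of analyticity follows the strategy of \cite{PT2}, which is to restrict to lines with positive direction. The cyclic matrices that isolate one moment are those of \cite{dlS}. Testing positivity on a truncated Fock space is in the spirit of \cite{McC}.

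Section \ref{sec:red} rewrites the norms as a function $G$ of positive matrices. In Section \ref{sec:nec} we compute the derivatives of $G$ for a subspace of $L_p$ and prove \eqref{eq:main}. Section \ref{sec:trace} contains the main step: \eqref{eq:main} forces $G$ to be analytic, and its Taylor coefficients form a positive trace on an ideal of a free algebra. In Section \ref{sec:A} the homogeneity of the norm produces a trace-scaling flow on the resulting von Neumann algebra, and hence a Haagerup $L_p$-space. Theorem \ref{thm:B} is proved in Section \ref{sec:B} with the help of free probability. The last section gives two consequences and some questions.

\section{Reduction to functions of positive matrices}\label{sec:red}

\subsection{Background}
The core of $\NN$ is its crossed product by a modular group. It carries a normal semifinite faithful trace $\tau$ and a dual action $\theta$ of $\R$ with $\tau\circ\theta_t=e^{-t}\tau$. For $0<p<\infty$, the space $L_p(\NN)$ consists of the $\tau$-measurable $x$ with $\theta_t(x)=e^{-t/p}x$ for all $t$, and for such $x$
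\begin{equation}\label{eq:tail}
\tau\big(1_{(v,\infty)}(|x|)\big)=v^{-p}\|x\|_p^p\qquad(v>0).
\end{equation}
Tracial spaces are written $L_m(\tau)$. No trace is normalized, and $\Tr\otimes\tau$ is again denoted by $\tau$. Linear maps act on matrices entry by entry.

We use the following permanence properties \cite{Oz,J05}. Commutative algebras and free group factors are QWEP. The QWEP property passes to $\ell_\infty$-products, weak$^*$ closures in representations, corners, ranges of (not necessarily normal) conditional expectations, crossed products by $\R$ and tracial free products.

By Raynaud's theorem \cite{Ray}, an ultraproduct of spaces $L_p(\NN_i)$ is a space $L_p(\NN)$, compatibly with matrix amplification, where $\NN$ is generated by a representation of $\prod_i\NN_i$. Taking an ultraproduct over the finite-dimensional subspaces, we see that \emph{it suffices to construct the embeddings in Theorems \ref{thm:A} and \ref{thm:B} on finite-dimensional subspaces}.

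\subsection{Gauges}
From now on $E$ has a basis $e_1,\dots,e_d$. Given $0<p<\infty$, put
\[
s=\frac p2,\qquad\kappa=\frac{\sin\pi s}{\pi},\qquad\ell=\Big\lfloor\frac p4\Big\rfloor .
\]
In Section \ref{sec:B} we shall meet functions that are not known in advance to come from an operator space, so we keep only the properties that are needed.

\begin{dfn}
A \emph{$p$-gauge} on $E$ is a function $F\ge0$ on the rectangular matrices over $E$ such that
\begin{itemize}
\item[(a)] $F(axb)\le\|a\|^p\|b\|^pF(x)$ for scalar matrices $a,b$;
\item[(b)] $F$ is upper semicontinuous on each $M_{m,n}(E)$;
\item[(c)] $F(x\oplus y)=F(x)+F(y)$.
\end{itemize}
It is \emph{represented in $L_p(\NN)$} if $F(x)=\|u(x)\|_p^p$ for some linear map $u:E\to L_p(\NN)$.
\end{dfn}

The main example is $F=\|\cdot\|_p^p$ on an operator space.

For $x=\sum a_i\otimes e_i\in M_{m,n}(E)$, let $a:\C^n\otimes\C^d\to\C^m$ be the block row $(a_1,\dots,a_d)$, and put $A(x)=a^*a\in M_n\otimes M_d$. Every positive matrix is of this form, and
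\[
A([x;y])=A(x)+A(y),\qquad A(xb)=(b^*\otimes1)A(x)(b\otimes1).
\]
If $A(x)\le A(y)$, then $x=cy$ for a contraction $c$. So (a) allows us to define
\[
G(A(x))=F(x).
\]
The function $G$ is nondecreasing, homogeneous of degree $s$, and invariant under conjugation by $U(n)\otimes1$. The first two properties make it continuous on the cone $\Omega_n$ of positive invertible elements of $M_n\otimes M_d$. Property (b) gives
\begin{equation}\label{eq:bdry}
G(A)=\lim_{\eps\downarrow0}G(A+\eps)\qquad(A\ge0),
\end{equation}
and (c) says that $G$ is additive over direct sums.

Call a triple $(A,C,D)$ with $A\in\Omega_n$ and $C,D\ge0$ \emph{admissible} if there is an orthogonal decomposition $\C^n=H_0\oplus\dots\oplus H_\ell$ such that $A$ is block tridiagonal with respect to the spaces $H_j\otimes\C^d$, $C$ is supported in $H_0\otimes\C^d$, and $D$ is supported in $H_\ell\otimes\C^d$. If $p<4$, all triples are admissible.

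\begin{lemma}\label{lem:translate}
A $p$-gauge $F$, put in place of $\|\cdot\|_p^p$, satisfies \eqref{eq:main} whenever $\dist_x(y,z)\ge\ell$ if and only if, for all admissible triples,
\begin{equation}\label{eq:S}
\kappa\,\big(G(A+C)+G(A+D)-G(A+C+D)-G(A)\big)\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Given an admissible triple, we may assume that the $H_j$ are coordinate subspaces. The Cholesky factor of $A$ is block bidiagonal, so $A=A(x)$ where each row of $x$ is supported in two consecutive blocks. If $C=A(y)$ and $D=A(z)$, then $\dist_x(y,z)\ge\ell$.

Conversely, suppose $\dist_x(y,z)\ge\ell$. For $j<\ell$ let $H_j$ be spanned by the coordinates at distance $j$ from the nonzero columns of $y$, and let $H_\ell$ be spanned by the others. Then $(A(x)+\eps,A(y),A(z))$ is admissible, and we conclude by \eqref{eq:bdry}.
\end{proof}

We identify a $d\times d$ operator matrix $Y$ with $1_n\otimes Y$. For $Y\in L_s(M_d\otimes\NN)_+$ put
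\[
G_Y(A)=\|A^{1/2}YA^{1/2}\|_s^s .
\]

\begin{lemma}\label{lem:Y}
A $p$-gauge represented in $L_p(\NN)$ satisfies $G=G_Y$ for some $Y\in L_s(M_d\otimes\NN)_+$. Conversely, if $G=G_Y$ on every $\Omega_n$, the gauge is represented in $L_p(M_d\otimes\NN)$.
\end{lemma}
\begin{proof}
If $Y=(u(e_i)u(e_j)^*)_{i,j}$, then $u(x)u(x)^*=aYa^*$, so $\|u(x)\|_p^p=G_Y(A(x))$. For the converse let $u(e_i)$ be the $i$-th row of $Y^{1/2}$ and use \eqref{eq:bdry}.
\end{proof}

\section{The case of a subspace of $L_p$}\label{sec:nec}

In this section $s$ is not an integer. We write $G^{(k)}(A)$ for the $k$-th derivative, a symmetric $k$-linear form on self-adjoint matrices, and $[B^k]$ for $[B,\dots,B]$.

Let $(\CC,\tau)$ be semifinite and let $Y$ be a positive measurable operator affiliated with $M_d\otimes\CC$. Put $T=Y(1+Y)^{-1}$, and for $A\in\Omega_n$
\begin{align*}
T_A&=Y^{1/2}(1+Y^{1/2}AY^{1/2})^{-1}Y^{1/2}\\
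&=T^{1/2}\big(1+T^{1/2}(A-1)T^{1/2}\big)^{-1}T^{1/2}.
\end{align*}
The last inverse is bounded and depends analytically on $A$. We have
\begin{equation}\label{eq:res}
T_A=T-T(A-1)T_A,\qquad\frac d{dt}\Big|_{t=0}T_{A+tB}=-T_ABT_A .
\end{equation}

Assume that $\tau(1_{(v,\infty)}(Y))=\gamma v^{-s}$ for some $\gamma$. Then $T\in L_m(\tau)$ for $m>s$, and $A\mapsto T_A$ is analytic with values in $L_m(\tau)$ when also $m\ge1$. For an integer $k>s$, let $\omega_k(A)$ be the symmetric $k$-linear form with
\[
\omega_k(A)[B^k]=\kappa(-1)^{k-1}(k-1)!\,\tau\big((T_AB)^k\big).
\]
By \eqref{eq:res} and the trace property, $\omega_k'=\omega_{k+1}$.

The numbers $\tau((TB)^k)$ for self-adjoint $B$ determine the traces of all words of length $k$ in the entries of $T$. Indeed they determine $\tau((TB)^k)$ for all $B$, and, with indices modulo $k$,
\begin{equation}\label{eq:cyclic}
\tau\big((TB)^k\big)=k\,\tau(T_{i_1j_1}\cdots T_{i_kj_k})\quad\text{for}\quad B=\sum_{m=1}^ke_{m,m+1}\otimes e_{j_m,i_{m+1}} .
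\end{equation}
We also need an identity that follows from the Beta integral and $\kappa^{-1}=\Gamma(s)\Gamma(1-s)$: for $k>s$,
\begin{equation}\label{eq:beta}
\kappa(-1)^{k-1}(k-1)!\int_0^\infty\Big(\frac v{1+v}\Big)^k\frac{s\,dv}{v^{s+1}}=s(s-1)\cdots(s-k+1).
\end{equation}

\begin{lemma}\label{lem:deriv}
Let $Y\in L_s(M_d\otimes\NN)_+$ and let $\CC$ be the core of $\NN$. Then $G_Y$ is real analytic on $\Omega_n$, and $G_Y^{(k)}=\omega_k$ for $k>s$.
\end{lemma}
\begin{proof}
If $\lambda=e^{-t/s}$, then
\begin{equation}\label{eq:scale}
\theta_t(T_A)=\lambda T_{\lambda A},\qquad\tau\circ\theta_t=\lambda^s\tau .
\end{equation}
So $\omega_k$ is homogeneous of degree $s-k$, and Euler's identity gives
\[
(s-k)\,\omega_k(A)=\omega_{k+1}(A)[A,\,\cdot\,].
\]
Use this formula to define $\omega_k$ for $0\le k<s$, by descending induction. If $\omega_{k+1}'=\omega_{k+2}$, the derivative of its right-hand side in the direction $B$ is
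\[
\omega_{k+2}(A)[A,B,\,\cdot\,]+\omega_{k+1}(A)[B,\,\cdot\,]=(s-k)\,\omega_{k+1}(A)[B,\,\cdot\,].
\]
Hence $\omega_k'=\omega_{k+1}$ for all $k\ge0$, and it remains to identify $\omega_0$. For $k>s$ we have $s(s-1)\cdots(s-k+1)\,\omega_0(A)=\omega_k(A)[A^k]$. Moreover $A^{1/2}T_AA^{1/2}=h(1+h)^{-1}$ with $h=A^{1/2}YA^{1/2}$. Now \eqref{eq:tail} and \eqref{eq:beta} give $\omega_0(A)=\|h\|_s^s$.
\end{proof}

\begin{prop}\label{prop:nec}
The function $G_Y$ satisfies \eqref{eq:S} for all admissible triples.
\end{prop}
\begin{proof}
Let $(A,C,D)$ be admissible. For $\lambda>0$ put $B=\lambda A-1$ and iterate \eqref{eq:res}:
\[
T_{\lambda A}=\sum_{j<\ell}(-TB)^jT+(-TB)^\ell T_{\lambda A}.
\]
Since $T$ is block diagonal and $B$ is block tridiagonal,
\[
W(\lambda):=D^{1/2}T_{\lambda A}C^{1/2}=D^{1/2}(-TB)^\ell T_{\lambda A}C^{1/2}.
\]
As $2\ell+2>s$, H\"older's inequality shows that $W$ is analytic with values in $L_2(\tau)$. Let $\psi(\lambda)=\tau(W(\lambda)^*W(\lambda))$. For $k>s$, the Leibniz rule and polarization of $\omega_{k+2}$ give
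\begin{align*}
-\kappa\,\psi^{(k)}(1)&=\kappa(-1)^{k+1}k!\sum_{i+j=k}\tau\big(C(T_AA)^iT_AD(T_AA)^jT_A\big)\\
&=\omega_{k+2}(A)[C,D,A^k].
\end{align*}
So $-\kappa\psi(\lambda)$ and $G_Y''(\lambda A)[C,D]$ have the same $k$-th derivative at $\lambda=1$. Both are multiples of $\lambda^{s-2}$, the first by \eqref{eq:scale}. Since $s$ is not an integer, they are equal. Thus
\[
\kappa\,G_Y''(A)[C,D]=-\kappa^2\psi(1)\le0 .
\]
Apply this to the admissible triples $(A+tC+t'D,C,D)$ and integrate over $0\le t,t'\le1$.
\end{proof}

\section{Construction of a trace from the $p$-norms}\label{sec:trace}

In this section we make the following assumption.
\begin{itemize}
\item[(H)] The number $p>0$ is not an even integer, $F$ is a $p$-gauge, and $G$ satisfies \eqref{eq:S} for all admissible triples. If $p>4$, then $G$ is of class $C^1$ on each $\Omega_n$.
\end{itemize}

\subsection{Analyticity}

\begin{lemma}
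The function $G$ is of class $C^1$ on $\Omega_n$ also when $p<4$.
\end{lemma}
\begin{proof}
Let $G_\eps(A)=\int G(gAg^*)\rho_\eps(g)\,dg$, where $\rho_\eps\ge0$ is a smooth compactly supported approximate identity on $GL_{nd}(\C)$. The functions $G_\eps$ are smooth, homogeneous of degree $s$, and converge to $G$ locally uniformly. They satisfy \eqref{eq:S}, because all triples are admissible. So $Q=-\kappa G_\eps''(A)$ is nonnegative on pairs of positive matrices. If $-A\le B\le A$, we may apply this to pairs taken from $\{A+B,A-B\}$, and we get
\[
|Q[B,B]|\le Q[A,A]=\kappa s(1-s)G_\eps(A).
\]
The second derivatives of $G_\eps$ are therefore locally bounded, uniformly in $\eps$, and Ascoli's theorem applies to the first derivatives.
\end{proof}

The next lemma is a variant of L\"owner's theorem; for related statements see \cite{BS,FHR}. In its proof, brackets denote divided differences.

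\begin{lemma}\label{lem:loewner}
Let $g:(-\delta,\infty)\to\R$ be continuous. Assume that
\[
\langle g(S+\eta\eta^*)\xi,\xi\rangle\ge\langle g(S)\xi,\xi\rangle
\]
for all self-adjoint matrices $S>-\delta$ and all vectors $\xi,\eta$ with $\langle S^j\xi,\eta\rangle=0$ for $0\le j<\ell$. Then $g$ is smooth, and $|g^{(j)}(0)|\le Kj!\,\delta^{-j}\sup_{[0,\delta]}|g|$ for all $j$, where $K$ depends only on $\ell$.
\end{lemma}
\begin{proof}
We may take $\delta=1$. Suppose first that $g$ is smooth. Take $S=\diag(\lambda_i)$ and $\xi=(1,\dots,1)$, and differentiate $\langle g(S+t\eta\eta^*)\xi,\xi\rangle$ at $t=0$. This gives
\[
\sum_{i,j}g[\lambda_i,\lambda_j]\eta_i\bar\eta_j\ge0
\]
whenever the measure $\sum\eta_i\delta_{\lambda_i}$ annihilates the polynomials of degree $<\ell$. Divided differences of order $\ell$ are such measures or limits of them. Hence the kernel $g[t,t',0,\dots,0]$, with $2\ell$ zeros, is positive semidefinite. This kernel is $h[t,t']$ for $h(t)=g[t,0,\dots,0]$. By L\"owner's theorem \cite{Don}, $h(t)=h(0)+\int t(1+tv)^{-1}d\mu(v)$ for a finite positive measure $\mu$ on $[0,1]$. That is,
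\begin{equation}\label{eq:rep}
g(t)=P(t)+\int_{[0,1]}\frac{t^{2\ell+1}}{1+tv}\,d\mu(v),\qquad\deg P\le2\ell .
\end{equation}
At equally spaced points $t_0,\dots,t_{2\ell+1}$ of $[0,1]$,
\[
g[t_0,\dots,t_{2\ell+1}]=\int\prod_i(1+t_iv)^{-1}d\mu(v)\ge2^{-2\ell-2}\|\mu\| .
\]
So $\|\mu\|$, and then the coefficients of $P$, are at most $K\sup_{[0,1]}|g|$.

The hypothesis is preserved by averaging the translates $g(\cdot+a)$ with $a\ge0$. By mollification and weak$^*$ compactness, \eqref{eq:rep} and these bounds hold for continuous $g$ too. They imply the lemma.
\end{proof}

\begin{prop}\label{prop:analytic}
The function $G$ is real analytic on $\Omega_n$.
\end{prop}
\begin{proof}
Fix $C\ge0$ and put $f(A)=-\kappa G'(A)[C]$. It suffices to show that $f$ is analytic. Let $A\ge\delta$, $0\le B\le1$ and $g(t)=f(A+tB)$. For $S>-\delta$ we have
\[
-\kappa\,G'(1\otimes A+S\otimes B)[\xi\xi^*\otimes C]=\langle g(S)\xi,\xi\rangle .
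\]
To see this, take $S$ diagonal. Invariance under diagonal unitaries allows us to replace $\xi\xi^*$ by its diagonal part, and the formula follows from additivity.

Let $\eta$ be as in Lemma \ref{lem:loewner}. The successive orthogonal differences of the spaces $\operatorname{span}(\xi,\dots,S^j\xi)$, $j<\ell$, together with their common orthogonal complement, make $S$ block tridiagonal. So the triple
\[
(1\otimes A+S\otimes B,\ \eps\,\xi\xi^*\otimes C,\ \eta\eta^*\otimes B)
\]
is admissible. Divide \eqref{eq:S} by $\eps$ and let $\eps\to0$: this shows that $g$ satisfies the hypothesis of Lemma \ref{lem:loewner}.

Hence, near each point of $\Omega_n$, the directional derivatives of $f$ exist and satisfy $|\partial_B^jf|\le K'j!\,\delta^{-j}$ for all $j$ and all $0\le B\le1$. In coordinates given by a basis of such matrices $B$, all pure partial derivatives of $f$ are locally bounded. So $f$ is locally in every Sobolev space, and is smooth. By the polarization formula, for $0\le B_i\le1$,
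\[
|f^{(j)}[B_1,\dots,B_j]|\le\frac1{j!}\sum_{I\subset\{1,\dots,j\}}\big|\partial^j_{\sum_{i\in I}B_i}f\big|\le K'(2j/\delta)^j\le K'j!\,(2e/\delta)^j .
\]
Thus $f$ is analytic.
\end{proof}

\subsection{The Taylor coefficients form a trace}
Let $\mathcal A$ be the free algebra on generators $X_{ij}$, $1\le i,j\le d$, with the involution $X_{ij}^*=X_{ji}$, and let $X=(X_{ij})\in M_d\otimes\mathcal A$.

\begin{lemma}\label{lem:phi}
There is a linear form $\varphi$ on $\mathcal A$ with $\varphi(PQ)=\varphi(QP)$ such that $\Phi=\Tr\otimes\varphi$ satisfies, for all $k,n\ge1$ and all self-adjoint $B\in M_n\otimes M_d$,
\begin{equation}\label{eq:taylor}
G^{(k)}(1)[B^k]=\kappa(-1)^{k-1}(k-1)!\,\Phi\big((XB)^k\big).
\end{equation}
\end{lemma}
\begin{proof}
Fix $k$, and let $\Lambda_n$ be the complex multilinear extension of $G^{(k)}(1)$ to $M_n\otimes M_d$. Additivity gives
\begin{equation}\label{eq:add}
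\Lambda_{n+n'}[B_1\oplus B_1',\dots,B_k\oplus B_k']=\Lambda_n[B_1,\dots,B_k]+\Lambda_{n'}[B_1',\dots,B_k'].
\end{equation}
In particular $\Lambda_n$ is the restriction of $\Lambda_{n+n'}$ to a corner, so we may assume $n\ge k$ and drop the index. For fixed $b_j\in M_d$, the form $\Lambda[a_1\otimes b_1,\dots,a_k\otimes b_k]$ is invariant under simultaneous unitary conjugation of the $a_j$. By Schur--Weyl duality it equals
\[
\sum_{\sigma\in\mathfrak S_k}c_\sigma\prod_{\text{cycles of }\sigma}\Tr(a_ja_{\sigma(j)}a_{\sigma^2(j)}\cdots),
\]
and $c_\sigma$ is its value at $a_j=e_{j,\sigma(j)}$. If $\sigma$ has several cycles, these matrices split into two nonempty groups supported in complementary corners, and \eqref{eq:add} gives $c_\sigma=0$.

Put $c(b_1,\dots,b_k)=\Lambda[e_{1,2}\otimes b_1,\dots,e_{k,1}\otimes b_k]$. Since $\Lambda$ is symmetric and invariant under permutation matrices, $c$ is cyclically invariant and
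\[
\Lambda[a_1\otimes b_1,\dots,a_k\otimes b_k]=\sum_{\sigma(1)=1}\Tr(a_{\sigma(1)}\cdots a_{\sigma(k)})\,c(b_{\sigma(1)},\dots,b_{\sigma(k)}).
\]
When the $b_j$ run over the matrix units, $(\Tr\otimes\id)(Xb_1\cdots Xb_k)$ runs exactly once over the words of length $k$. So we can define $\varphi$ on these words by
\[
\kappa(-1)^{k-1}\Phi(Xb_1\cdots Xb_k)=c(b_1,\dots,b_k),
\]
and put $\varphi(1)=0$. This form is tracial and satisfies \eqref{eq:taylor}.
\end{proof}

\subsection{Positivity}
Let $J\subset\mathcal A$ be the ideal spanned by the words of length at least $\ell+1$.

\begin{lemma}\label{lem:pos}
We have $\varphi(P^*P)\ge0$ for all $P\in J$.
\end{lemma}
\begin{proof}
Let $B=\sum B_{ab}\otimes e_{ab}$ be self-adjoint, and let $\xi=(\xi_j)$ and $\eta=(\eta_i)$ be in $\C^n\otimes\C^d$. Define
\[
P_m=\eta^*(XB)^mX\xi=\sum\langle B_{j_0i_1}\cdots B_{j_{m-1}i_m}\xi_{j_m},\eta_{i_0}\rangle\,X_{i_0j_0}\cdots X_{i_mj_m}\in\mathcal A .
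\]
Polarizing \eqref{eq:taylor} and using Taylor's formula, we get for fixed $B$, $\xi$ and $L$
\begin{multline}\label{eq:hess}
-\kappa^{-1}G''(1+\eps B)[\xi\xi^*,\eta\eta^*]\\
=\sum_{m+m'\le2L}(-\eps)^{m+m'}\varphi(P_m^*P_{m'})+O\big(\eps^{2L+1}\|\eta\|^2\big).
\end{multline}
We shall choose $B,\xi,\eta$ so that the right-hand side tends to $\varphi(P^*P)$.

Let $P$ have degree $L+1$. Take for $\C^n$ the space with orthonormal basis $\delta_{w,j}$, where $1\le j\le d$ and $w$ is a word of length $|w|\le L$ in the letters $(a,b)\in\{1,\dots,d\}^2$. Let $V_{ab}\delta_{w,j}=\delta_{(a,b)w,j}$ if $|w|<L$, and $V_{ab}\delta_{w,j}=0$ if $|w|=L$. Put
\[
B_{ab}=V_{ab}+V_{ba}^*,\qquad\xi_j=\delta_{\emptyset,j},
\]
and write $B_w$ for the product of the $B_{ab}$ along $w$. For $|w|\le L$, the vector $B_w\xi_j$ is $\delta_{w,j}$ plus a combination of basis vectors with shorter words. So these vectors form a basis.

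The words $X_{i_0j_0}\cdots X_{i_mj_m}$ correspond bijectively to the triples $(i_0,w,j_m)$ with $w=(j_0,i_1)\cdots(j_{m-1},i_m)$. Define $\eta=\eta(\eps)$ by requiring that, for $|w|\le L$, the number $(-\eps)^{|w|}\langle B_w\xi_j,\eta_i\rangle$ be the coefficient in $P$ of the word corresponding to $(i,w,j)$. Then $\|\eta\|=O(\eps^{-L})$. For $m\le L$, $(-\eps)^mP_m$ is the homogeneous part of $P$ of degree $m+1$. For $m>L$ it tends to $0$ with $\eps$. So the right-hand side of \eqref{eq:hess} tends to $\varphi(P^*P)$.

Finally, let $H_m$ be spanned by the $\delta_{w,j}$ with $|w|=m$ if $m<\ell$, and let $H_\ell$ be spanned by the others. Then $B$ is block tridiagonal and $\xi_j\in H_0$. Also $\eta_i\in H_\ell$, because $P\in J$. Thus $(1+\eps B,t\xi\xi^*,t\eta\eta^*)$ is admissible for small $\eps$ and all $t>0$. Letting $t\to0$ in \eqref{eq:S} shows that the left-hand side of \eqref{eq:hess} is nonnegative.
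\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We use two standard facts on traces, in the following form. If $J$ is an algebra, $J^2$ denotes the span of its products.

\begin{lemma}\label{lem:GNS}
Let $J$ be a $*$-ideal in a $*$-algebra $\mathcal B$. Let $\varphi$ be a linear form on $J^2$ with $\varphi(a^*a)\ge0$ and $\varphi(ab)=\varphi(ba)$ for $a,b\in J$. Assume that left multiplication by each element of $\mathcal B$ is bounded on $J$ for the seminorm $\varphi(a^*a)^{1/2}$. Then there are a von Neumann algebra $\CC$ with a normal semifinite faithful trace $\tau$ and a $*$-homomorphism $\rho:\mathcal B\to\CC$ such that $\rho(J^2)$ is weak$^*$ dense in $\CC$, is contained in $L_2(\tau)$, and $\tau(\rho(ab))=\varphi(ab)$ for $a,b\in J^2$.
\end{lemma}
\begin{proof}
Left multiplication is a $*$-representation of $\mathcal B$ on the separated completion of $J$. The closure $H$ of $J^2$ is invariant, and it is the essential subspace for the action of $J$. So $J$ acts nondegenerately on $H$, and $J^2J^2$ is total in $H$. Hence the image of $J^2$ in $H$ is a Hilbert algebra. Let $\CC$ be its left von Neumann algebra, with its natural trace \cite[Part I, Chapters 5 and 6]{Dix}. The action of $\mathcal B$ commutes with right multiplications, so it takes values in $\CC$.
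\end{proof}

\begin{lemma}\label{lem:unique}
Let $(\CC,\tau)$ and $(\CC',\tau')$ be semifinite, and let $T\in M_d\otimes\CC$ and $T'\in M_d\otimes\CC'$ be self-adjoint. Assume that all sufficiently long words $w$ in their entries are integrable and satisfy $\tau(w(T))=\tau'(w(T'))$. Let $\DD$ and $\DD'$ be the weak$^*$ closed algebras generated by the entries, without adjoining a unit. Then the traces are semifinite on $\DD$ and $\DD'$, and $T_{ij}\mapsto T'_{ij}$ extends to a trace preserving isomorphism $\DD\to\DD'$.
\end{lemma}
\begin{proof}
The long words span a $*$-ideal $I$ in the algebra generated by the entries of $T$. Since $\ker T^k=\ker T$, the ideal and the algebra have the same essential subspace, so $I$ is weak$^*$ dense in $\DD$. Hence $\tau$ is semifinite on $\DD$. The closure of $I$ in $L_2(\DD,\tau)$ is a left $\DD$-module, so it is $L_2(\DD,\tau)e$ for a projection $e$, and $e=1_\DD$ by weak$^*$ density. The same holds for $T'$. Thus $w(T)\mapsto w(T')$ extends to a unitary between the $L_2$-spaces, which implements the isomorphism. This isomorphism preserves $\tau(b^*xb)$ for $b\in I$ and $x\in\DD$. For $x\ge0$, the supremum over the unit ball of $I$ is $\tau(x)$, by Kaplansky's theorem.
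\end{proof}

\begin{thm}\label{thm:gauge}
Under assumption {\rm(H)}, $G=G_Y$ for some von Neumann algebra $\NN$ with separable predual and some $Y\in L_s(M_d\otimes\NN)_+$. The core of $\NN$ is the weak$^*$ closed algebra generated by the entries of $Y(1+Y)^{-1}$.
\end{thm}
\begin{proof}
Let $\gamma=G(1_d)$. If $\gamma=0$ then $G=0$, so assume $\gamma>0$.

\emph{Step 1: the semifinite algebra.} Since $G(\lambda1_d)=\gamma\lambda^s$, formulas \eqref{eq:taylor} and \eqref{eq:beta} give
\begin{equation}\label{eq:mom}
\Phi(X^k)=\gamma\int_0^\infty\Big(\frac v{1+v}\Big)^k\frac{s\,dv}{v^{s+1}}\qquad(k>s).
\end{equation}
This sequence is bounded. By Lemma \ref{lem:pos}, $\|Q\|=\Phi(Q^*Q)^{1/2}$ is a Hilbertian seminorm on $M_d\otimes J$. The Cauchy--Schwarz inequality gives
\[
\|X^kQ\|^2\le\|X^{k-1}Q\|\,\|X^{k+1}Q\|
\]
for $k\ge1$, and $\|X^kQ\|^2=\Phi(X^{2k}QQ^*)\le\Phi(X^{4k})^{1/2}\|QQ^*\|$ for large $k$. A bounded log-convex sequence is nonincreasing, so $\|XQ\|\le\|Q\|$. Therefore Lemma \ref{lem:GNS} applies to $\mathcal A$, $J$ and $\varphi$. It gives $(\CC,\tau)$, acting on a separable Hilbert space, and a self-adjoint contraction $T=\rho(X)$ whose entries generate $\CC$. For words of length at least $k_0=4\ell+4$ we have $\tau(w(T))=\varphi(w)$.

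Let $\nu$ be the spectral distribution of $T$ for $\tau$. The finite measure $t^{k_0}d\nu(t)$ on $[-1,1]$ is determined by its moments. By \eqref{eq:mom}, away from $0$ the measure $\nu$ is the image of $\gamma sv^{-s-1}dv$ under $v\mapsto v/(1+v)$. So $T\ge0$, the operator $1-T$ is injective, and $Y=T(1-T)^{-1}$ is measurable with $\tau(1_{(v,\infty)}(Y))=\gamma v^{-s}$.

The forms $\omega_k$ of Section \ref{sec:nec} are thus defined for $Y$, and $G^{(k)}(1)=\omega_k(1)$ for all $k\ge k_0$. Since $\omega_k'=\omega_{k+1}$, Proposition \ref{prop:analytic} and analytic continuation give
\begin{equation}\label{eq:match}
G^{(k)}=\omega_k\quad\text{on every }\Omega_n\qquad(k\ge k_0).
\end{equation}

\emph{Step 2: the flow.} For $\lambda>0$ let $T(\lambda)=\lambda T_{\lambda1}=\lambda Y(1+\lambda Y)^{-1}$. By \eqref{eq:match} and the homogeneity of $G$,
\[
\tau\big((T(\lambda)B)^k\big)=\lambda^s\tau\big((TB)^k\big)\qquad(k\ge k_0).
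\]
By \eqref{eq:cyclic}, $\tau(w(T(\lambda)))=\lambda^s\tau(w(T))$ for long words. The entries of $T(\lambda)$ generate $\CC$, because $T$ is a continuous function of $T(\lambda)$ vanishing at $0$. Lemma \ref{lem:unique} gives an automorphism $\alpha_\lambda$ of $\CC$ with
\[
\alpha_\lambda(Y)=\lambda Y,\qquad\tau\circ\alpha_\lambda=\lambda^s\tau .
\]
As $Y$ generates $\CC$, we have $\alpha_\lambda\alpha_\mu=\alpha_{\lambda\mu}$. For long words, $\lambda\mapsto w(T(\lambda))$ is continuous in $L_2(\tau)$, so the unitaries implementing $\alpha_\lambda$ are strongly continuous. Thus $\theta_t=\alpha_{\exp(-t/s)}$ is a continuous action of $\R$, with $\tau\circ\theta_t=e^{-t}\tau$ and $\theta_t(Y)=e^{-t/s}Y$.

\emph{Step 3: conclusion.} Let $\NN$ be the fixed point algebra of $\theta$. By Takesaki's structure theory \cite[Chapters X and XII]{Tak}, $(\CC,\theta,\tau)$ is the core of $\NN$ with its dual action and trace. We recall the reason. The operator valued weight $\EE=\int\theta_t\,dt$ is semifinite, because it is bounded on $f(Y_{ii})$ for $0\le f\in C_c(0,\infty)$ and the supports of these operators have supremum $1$. If $\psi$ is a normal semifinite faithful weight on $\NN$, the density $h$ of $\psi\circ\EE$ with respect to $\tau$ satisfies $\theta_t(h)=e^{-t}h$, and $h^{it}$ implements the modular group of $\psi$. Landstad's characterization of dual actions then identifies $\CC$ with the crossed product.

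Hence $Y\in L_s(M_d\otimes\NN)_+$. By Lemma \ref{lem:deriv} and \eqref{eq:match}, $G-G_Y$ is a polynomial on $\Omega_n$. It is homogeneous of degree $s$, which is not an integer, so it is zero. By \eqref{eq:bdry}, $G=G_Y$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The conditions are necessary by Lemma \ref{lem:Y}, Proposition \ref{prop:nec}, Lemma \ref{lem:translate} and the smoothness of $L_p$ for $p>1$ \cite{PX}. For the converse we may take $E$ finite-dimensional. If $p>4$, the function $F=\|\cdot\|_p^p$ is convex and G\^ateaux differentiable, hence $C^1$. Then $G$ is $C^1$ on $\Omega_n$, since it is the composition of $F$ with $A\mapsto A^{1/2}$. So (H) holds in all cases, and Theorem \ref{thm:gauge} and Lemma \ref{lem:Y} give the embedding.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

A classical symmetric stable variable is the product of a Gaussian and the square root of a positive stable variable. We imitate this by multiplying, first on the right and then on the left, by free elements with a power tail. The effect on logarithmic determinants can be computed exactly, and Theorem \ref{thm:gauge} turns the result into an embedding.

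\subsection{Limits of logarithmic determinants}
A \emph{finite model} is a linear map $u:E\to\PP$, where $\PP$ is a von Neumann algebra with a finite normal faithful trace $\tau$. We put
\[
L_u(x)=\tau\log(1+|u(x)|^2),
\]
and call the model QWEP if $\PP$ is QWEP.

\begin{lemma}\label{lem:tolog}
Let $0<q\le2$. A $q$-gauge represented in $L_q(\MM)$ is the pointwise limit of $L_{u_j}$ for a sequence of finite models $u_j$, which are QWEP if $\MM$ is.
\end{lemma}
\begin{proof}
Let $u:E\to L_q(\MM)$ represent the gauge. If $q=2$, identify $u(E)$ with $\ell_2^k$. Then take $\PP_j=\ell_\infty^k$ with $j$ times the counting measure, and $u_j=j^{-1/2}u$.

If $q<2$, let $\CC$ be the core of $\MM$, with its trace multiplied by $\pi^{-1}\sin(\pi q/2)$. By \eqref{eq:tail}, $\tau\log(1+|u(x)|^2)=\|u(x)\|_q^q$. Put
\[
h=\sum_i\big(|u(e_i)|^2+|u(e_i)^*|^2\big),\qquad f_j=1_{[1/j,j]}(h).
\]
Then $u_j=f_ju(\cdot)f_j$ is a finite model in $f_j\CC f_j$, and $u_j(x)\to u(x)$ in measure. The singular numbers satisfy
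\[
\mu_t(u_j(x))\le\mu_t(u(x))\le\liminf_j\mu_t(u_j(x))
\]
by \cite[Lemmas 2.5 and 3.4]{FK}. Since $L_{u_j}(x)=\int_0^\infty\log(1+\mu_t(u_j(x))^2)\,dt$, dominated convergence finishes the proof.
\end{proof}

\begin{lemma}\label{lem:fromlog}
Let $0<p<2$, and let $F$ satisfy conditions {\rm(a)} and {\rm(b)} of a $p$-gauge. Assume that there are finite models $u_j$ with $L_{u_j}(x)\to F(x)$ whenever $A(x)$ is invertible. Then $F$ is a $p$-gauge represented in some $L_p(\NN)$. The algebra $\NN$ has separable predual, and is QWEP if the models are.
\end{lemma}
\begin{proof}
Let $(\PP_j,\tau_j)$ be the algebra of $u_j$, and put $Y_j=(u_j(e_a)u_j(e_b)^*)_{a,b}$. Then $L_{u_j}(x)=L_j(A(x))$, where
\[
L_j(A)=\tau_j\log(1+Y_j^{1/2}AY_j^{1/2}).
\]
Define $T_j$ and $T_{j,A}$ from $Y_j$ as in Section \ref{sec:nec}. We have $L_j'(A)[C]=\tau_j(T_{j,A}C)$, so for $C,D\ge0$
\[
L_j''(A)[C,D]=-\tau_j(T_{j,A}CT_{j,A}D)\le0 .
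\]
Since $\kappa>0$, each $L_j$ satisfies \eqref{eq:S}. It is also additive over direct sums. Both properties pass to $G$, using \eqref{eq:bdry} for singular matrices. So Theorem \ref{thm:gauge} gives $\NN$, its core $(\CC,\tau)$, and $Y$ and $T$. By Lemma \ref{lem:Y} it only remains to show that $\NN$ is QWEP when the $\PP_j$ are.

The numbers $\tau_j(T_j)\le L_j(1_d)$ are bounded. So the functions
\[
L_j(1+B)-L_j(1)=\sum_{k\ge1}\frac{(-1)^{k-1}}k\tau_j\big((T_jB)^k\big)
\]
extend holomorphically to $\|B\|<1$, with local bounds independent of $j$. They converge for self-adjoint $B$, so their Taylor coefficients converge by Vitali's theorem. By Lemma \ref{lem:deriv} and \eqref{eq:cyclic},
\[
\tau_j(w(T_j))\to\kappa\,\tau(w(T))\quad\text{for every nonempty word }w .
\]
Apply Lemma \ref{lem:GNS} to $\mathcal B=\prod_j\PP_j$, the ideal of sequences bounded in $L_2(\tau_j)$, and the limit of the $\tau_j$ along a free ultrafilter. The resulting algebra $(\CC',\tau')$ is generated by a representation of $\mathcal B$, so it is QWEP. By Lemma \ref{lem:unique} with $T'=\rho((T_j)_j)$, the algebra $\CC$ is isomorphic to a subalgebra of $\CC'$ on which $\tau'$ is semifinite. Such a subalgebra is the range of a conditional expectation from a corner of $\CC'$, so $\CC$ is QWEP. Averaging $\theta$ with an invariant mean gives a conditional expectation of $\CC$ onto $\NN$, so $\NN$ is QWEP.
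\end{proof}

\subsection{Multiplication by a circular element}
Let $(\PP,\tau)$ be finite. Form the free product of $\PP$ with the algebra generated by a circular element $c$, extend $\tau$ with the same total mass, and let $\EE$ be the conditional expectation onto $\PP$. Scale $c$ so that
\[
\EE(cyc^*)=\EE(c^*yc)=\tau(y)1\qquad(y\in\PP).
\]
For $R\in(M_n\otimes\PP)_+$ and $\alpha\in M_n^+$, put $H_R(\alpha)=\tau\log(1+R^{1/2}\alpha R^{1/2})$. This function is concave, and its gradient is
\begin{equation}\label{eq:grad}
\nabla H_R(\alpha)=(\id\otimes\tau)\big(R^{1/2}(1+R^{1/2}\alpha R^{1/2})^{-1}R^{1/2}\big)\in M_n^+ .
\end{equation}
For $n=1$ the next lemma is the free form of a known formula for correlated Gaussian matrices (see \cite{HLN}).

\begin{lemma}\label{lem:dyson}
For $R,S\in(M_n\otimes\PP)_+$ there are $\alpha,\beta\in M_n^+$ such that $\beta=\nabla H_R(\alpha)$, $\alpha=\nabla H_S(\beta)$ and
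\[
\tau\log(1+S^{1/2}c^*RcS^{1/2})=H_R(\alpha)+H_S(\beta)-\Tr(\alpha\beta).
\]
\end{lemma}
\begin{proof}
Any solution satisfies $\beta\le(\id\otimes\tau)(R)$ and $\alpha\le(\id\otimes\tau)(S)$. By compactness we may therefore assume that $R$ and $S$ are invertible. The operator $W=\left(\begin{smallmatrix}0&c\\c^*&0\end{smallmatrix}\right)$ is semicircular over $M_{2n}\otimes\PP$, with covariance
\[
\chi(b)=\EE(WbW)=\diag\big((\id\otimes\tau)(b_{22}),(\id\otimes\tau)(b_{11})\big).
\]
For $v\ge0$ and $\operatorname{Im}z>0$, the Cauchy transform $g=\EE((z-\sqrt vW)^{-1})$ satisfies $g=(z-v\chi(g))^{-1}$; see \cite[Chapters 9 and 10]{MS}. Take $z=ib$ with $b=\diag(R^{-1},S^{-1})$. Then $m=\EE((b+i\sqrt vW)^{-1})$ satisfies $m=(b+v\chi(m))^{-1}$. Put $\beta_v=(\id\otimes\tau)(m_{11})$ and $\alpha_v=(\id\otimes\tau)(m_{22})$. Computing the diagonal blocks by Schur complements, we get
\begin{align*}
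m_{11}&=\EE\big((R^{-1}+vcSc^*)^{-1}\big)=(R^{-1}+v\alpha_v)^{-1},\\
m_{22}&=\EE\big((S^{-1}+vc^*Rc)^{-1}\big)=(S^{-1}+v\beta_v)^{-1}.
\end{align*}
So $\alpha_v$ and $\beta_v$ are positive and smooth in $v$, with $\beta_v=\nabla H_R(v\alpha_v)$ and $\alpha_v=\nabla H_S(v\beta_v)$.

The function $f(v)=\tau\log(1+vS^{1/2}c^*RcS^{1/2})$ satisfies
\[
vf'(v)=\tau(1-S^{-1}m_{22})=\tau(v\beta_vm_{22})=v\Tr(\alpha_v\beta_v).
\]
By the two gradient equations, $H_R(v\alpha_v)+H_S(v\beta_v)-v\Tr(\alpha_v\beta_v)$ also has derivative $\Tr(\alpha_v\beta_v)$. Both functions vanish at $v=0$, so they agree at $v=1$.
\end{proof}

\subsection{Lowering the exponent}

\begin{prop}\label{prop:step}
Let $0<q\le2$, $0<r<\infty$ and $1/p=1/q+1/r$. Let $F$ be a $q$-gauge represented in $L_q(\MM)$. Then
\[
F_r(x)=\inf\big\{F(y)^{1/q}\|b\|_r:\ x=yb\big\}^p
\]
is a $p$-gauge represented in some $L_p(\NN)$. The algebra $\NN$ has separable predual, and is QWEP if $\MM$ is.
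\end{prop}
\begin{proof}
We may assume $F\ne0$. Clearly $F_r$ satisfies (a). If $x=yb$ and $\alpha=(b^*b+\eps)^{-1}$, then $F(x\alpha^{1/2})\le F(y)$. So the infimum may be restricted to $b=\alpha^{-1/2}$ with $\alpha>0$. Put
\[
\sigma=\frac r{r+2},\qquad\psi(t)=(1-\sigma)(\sigma/t)^{r/2}.
\]
Optimizing over scalar multiples of $\alpha$ shows that
\begin{equation}\label{eq:inf}
\widetilde F(x)=\inf_{\alpha>0}\big(F(x\alpha^{1/2})+\Tr\psi(\alpha)\big)
\end{equation}
is a positive constant times $F_r(x)$. As an infimum of continuous functions, $\widetilde F$ satisfies (b). We check that Lemma \ref{lem:fromlog} applies to it.

Let $u_j:E\to\PP_j$ be given by Lemma \ref{lem:tolog}. Add to $\PP_j$ the direct summand $L_\infty[1/j,j]$, with the measure $\pi^{-1}\sin(\pi\sigma)\,\sigma v^{-\sigma-1}dv$, and let $g_j$ be the function $v$ in this summand. Then $\tau\log(1+tg_j)\to t^\sigma$ for $t\ge0$. Adjoin a circular element $c_j$ as above, and define the finite model
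\[
\widetilde u_j(e)=u_j(e)\,c_j\,g_j^{1/2}\qquad(e\in E).
\]
It is QWEP if $\MM$ is. Fix $x$ with $n$ columns and $A(x)$ invertible. We claim that $L_{\widetilde u_j}(x)\to\widetilde F(x)$.

\emph{The limiting problem.} Let $G$ be the function associated with $F$. The function
\[
H(\alpha)=F(x\alpha^{1/2})=G\big((\alpha^{1/2}\otimes1)A(x)(\alpha^{1/2}\otimes1)\big)
\]
is homogeneous of degree $q/2$. It is smooth for $\alpha>0$, by Lemma \ref{lem:deriv} if $q<2$ and by linearity if $q=2$. If $A(x)\ge\delta$, then $H(\alpha)\ge\delta^{q/2}G(1_d)\Tr\alpha^{q/2}$, and $G(1_d)>0$. So the infimum in \eqref{eq:inf} is attained at some $\alpha_*>0$. There
\[
\beta_*:=\nabla H(\alpha_*)=-\psi'(\alpha_*)=(\sigma\alpha_*^{-1})^{1/(1-\sigma)} .
\]
It follows that
\begin{equation}\label{eq:crit}
\alpha_*=\sigma\beta_*^{\sigma-1},\qquad\widetilde F(x)=H(\alpha_*)+\Tr\beta_*^\sigma-\Tr(\alpha_*\beta_*).
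\end{equation}

\emph{The approximating problems.} Let $R_j=|u_j(x)|^2$ and $S_j=1_n\otimes g_j$. Lemma \ref{lem:dyson} gives $\alpha_j$ and $\beta_j$ with
\begin{equation}\label{eq:approx}
L_{\widetilde u_j}(x)=H_{R_j}(\alpha_j)+H_{S_j}(\beta_j)-\Tr(\alpha_j\beta_j).
\end{equation}
We have $H_{R_j}(\alpha)=L_{u_j}(x\alpha^{1/2})\to H(\alpha)$ and $H_{S_j}(\beta)\to\Tr\beta^\sigma$. These functions are concave and differentiable, so they and their gradients converge locally uniformly on the positive invertible matrices \cite[Theorems 10.8 and 25.7]{Roc}.

The matrix $\alpha_j$ is a fixed point of $\Gamma_j=\nabla H_{S_j}\circ\nabla H_{R_j}$, and it is invertible because $g_j\ne0$. By \eqref{eq:grad}, each $\nabla H_R$ reverses the order and satisfies $\nabla H_R(\mu\alpha)\ge\mu^{-1}\nabla H_R(\alpha)$ for $\mu\ge1$. Hence $\Gamma_j$ preserves the order, and
\[
\Gamma_j(\mu\alpha)\le\mu\Gamma_j(\alpha)\ \text{ if }\mu\ge1,\qquad\Gamma_j(\mu\alpha)\ge\mu\Gamma_j(\alpha)\ \text{ if }0<\mu\le1 .
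\]
By homogeneity and \eqref{eq:crit},
\[
\Gamma_j(\lambda\alpha_*)\to\lambda^{(1-q/2)(1-\sigma)}\alpha_*\qquad(\lambda>0),
\]
and the exponent lies in $[0,1)$. Fix $\lambda>1$. For large $j$ we have the strict inequalities $\Gamma_j(\lambda\alpha_*)<\lambda\alpha_*$ and $\Gamma_j(\lambda^{-1}\alpha_*)>\lambda^{-1}\alpha_*$. Let $\mu$ be the least number with $\alpha_j\le\mu\lambda\alpha_*$. If $\mu\ge1$, then
\[
\alpha_j=\Gamma_j(\alpha_j)\le\mu\Gamma_j(\lambda\alpha_*)<\mu\lambda\alpha_* ,
\]
which contradicts minimality. So $\alpha_j\le\lambda\alpha_*$. The same argument with the greatest $\mu>0$ such that $\alpha_j\ge\mu\lambda^{-1}\alpha_*$ gives $\alpha_j\ge\lambda^{-1}\alpha_*$.

Therefore $\alpha_j\to\alpha_*$, and $\beta_j=\nabla H_{R_j}(\alpha_j)\to\beta_*$. The claim follows from \eqref{eq:approx} and \eqref{eq:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $F$ is a gauge on $E$ represented by $u$, then $x\mapsto F(x^*)$ is a gauge on the conjugate space, represented in the same algebra by $\bar e\mapsto u(e)^*$. So Proposition \ref{prop:step} also holds for factorizations $x=ay$.

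Let $E\subset L_q(\MM)$ be finite-dimensional, and define $r$ by $1/p=1/q+2/r$. Apply the proposition to $F=\|\cdot\|_q^q$, first on the right and then on the left. We obtain a linear map $u:E\to L_p(\NN)$, with $\NN$ QWEP if $\MM$ is, such that
\begin{equation}\label{eq:final}
\|u(x)\|_p=\inf\{\|a\|_r\|y\|_q\|b\|_r:\ x=ayb\}.
\end{equation}
Since $\frac1{2p}=\frac1r+\frac1{2q}$, every scalar matrix satisfies $\|a\|_{2p}=\min\{\|a'\|_r\|a''\|_{2q}:a=a'a''\}$. By \eqref{eq:Sp}, used for $q$ and for $p$, the right-hand side of \eqref{eq:final} is the norm of $x$ in $S_p[E]$. So $u$ is completely isometric. The ultraproduct argument of Section \ref{sec:red} completes the proof.
\end{proof}

\section{Other applications}

The adjoint of a complete isometry is a complete metric surjection. Theorem \ref{thm:B} thus has the following dual form.

\begin{cor}
If $2\le q<p\le\infty$, every noncommutative $L_q$-space is completely isometric to a quotient of a noncommutative $L_p$-space. In particular it is completely isometric to a quotient of a von Neumann algebra by a weak$^*$ closed subspace.
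\end{cor}

The statement on QWEP leads to a result about matrices only.

\begin{cor}\label{cor:fd}
Let $1\le p<q\le2$ and $\eps>0$. Let $E$ be a finite-dimensional subspace of $L_q(\MM)$ with $\MM$ QWEP, for example $S_q^n$ or $\ell_q^n$. For some $m$ there is an injective linear map $w:E\to S_p^m$ with $\|w\|_{cb}\|w^{-1}\|_{cb}\le1+\eps$.
\end{cor}
\begin{proof}
The proof of Theorem \ref{thm:B} embeds $E$ in $L_p(\NN)$, with $\NN$ QWEP and with separable predual. By \cite{AHW}, such an algebra embeds with a normal faithful conditional expectation into an Ocneanu ultraproduct of matrix algebras. The latter is a corner of Raynaud's ultraproduct \cite{AH}. So $E$ embeds completely isometrically into an ultraproduct of spaces $S_p^{m_j}$. After passing to a subsequence, we have uniformly bounded maps $w_j:E\to S_p^{m_j}$ with $\|w_j(x)\|_p\to\|x\|_p$ for every matrix $x$.

We need uniformity in the size of $x$. Let $K$ be the set of all matrices over $E$ with $\|x\|_p=1$, and put $f_j(x)=\|w_j(x)\|_p^p$. This is a bounded sequence in $\ell_\infty(K)=C(\beta K)$. Junge's Fubini theorem \cite{J04} states that for bounded families $a_k(i)$ and $b_k(j)$ in noncommutative $L_p$-spaces, $1\le k\le d$, the two iterated limits of $\|\sum_ka_k(i)\otimes b_k(j)\|_p$ along any two ultrafilters are equal. It follows that $f_j\to1$ at every point of $\beta K$, hence weakly. By Mazur's lemma, some convex combination $\sum\lambda_jf_j$ is uniformly as close to $1$ as we wish. Take $w=\bigoplus_j\lambda_j^{1/p}w_j$.
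\end{proof}

\bigskip

Three questions are left open. We do not know whether the differentiability assumption in Theorem \ref{thm:A} is redundant for $p>4$. The completely isomorphic embedding of Junge and Parcet preserves hyperfiniteness \cite{JP06}, whereas our construction uses free products and does not decide whether a hyperfinite $\NN$ is possible in Theorem \ref{thm:B} when $\MM$ is hyperfinite. Finally, the proof of Corollary \ref{cor:fd} gives no estimate of $m$ in terms of $n$ and $\eps$.

\end{document}
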